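# Satellite Renormalization and Locally Connected Julia Sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quadratic polynomials which are infinitely satellite renormalizable with rotation numbers $\pm1/q_1,\pm1/q_2,\dots$ are studied, where all $q_n$ exceed an absolute constant. It is proved that the Julia set fails to be locally connected exactly when $q_n$ dominates a tower of exponentials of height $n-O(1)$. This determines the threshold in the construction of Douady and Hubbard. Local connectivity is obtained without *a priori* complex bounds, which are known to fail when $q_n\to\infty$.

**Contents**

0. Introduction
1. Satellite Polynomials, External Rays, and Puzzle Pieces
2. Near-Parabolic Renormalization and Charts
3. Bounds for Periodic External Rays
4. Pull-Backs of Puzzle Pieces
5. The Local Connectivity of Satellite Julia Sets

## 0. Introduction

Let $P_c(z)=z^2+c$ and let $J_c$ be its Julia set. Jiang [JI] asks for which $c$ the set $J_c$ is locally connected. Yoccoz proved local connectivity when all cycles are repelling and $P_c$ is at most finitely renormalizable. For an infinitely renormalizable polynomial, [JI] derives it from unbranched *a priori* complex bounds. Such bounds are now known for real polynomials [LS, LY], for bounded combinatorics [KA, DL], and for several unbounded primitive classes (see [KKL]).

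In the other direction, Douady and Hubbard constructed Julia sets which are not locally connected (see [MI, SO]). One starts on the main cardioid and passes from each hyperbolic component to its satellite at internal angle $\pm1/q_n$, with $q_n$ growing fast enough. Milnor [MI] raised the question of how fast, and proposed the convergence of $\sum q_{n+1}^{-1/q_n}$ as a test. Levin [LE] found explicit sufficient conditions, and Dezotti and Roesch [DR] proposed a conjectural model. A converse cannot come from the theorem in [JI], because there are no *a priori* bounds when $q_n\to\infty$ [BLOT].

We prove a necessary and sufficient condition. Let $e_0=1$ and $e_{k+1}=\exp(e_k)$, and let $\log^*q$ be the least $k$ with $q\le e_k$. There is an absolute constant $N$ such that, if all $q_n\ge N$, then
$$J_c\ \text{is locally connected}\iff \liminf_{n\to\infty}\,(\log^*q_n-n)=-\infty .$$

In §1, we describe the rays which bound the puzzle pieces. In §2, we recall the near-parabolic renormalization of Inou and Shishikura [IS]. Cheraghi and Shishikura [CS] applied it to these parameters and proved that the Mandelbrot set is locally connected at them. Cheraghi and Pedramfar (see [CP]) have announced a dichotomy of Herman–Yoccoz type for the postcritical set. The short half of our theorem, the failure of local connectivity, uses the same mechanism.

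The main new result is the other half. Near-parabolic renormalization controls the critical orbit, but the small Julia sets are not contained in the domains of the renormalized maps. In §3, we prove uniform bounds for the periodic rays which enclose them. These bounds are analogous to those of Dudko and Lim [DLi] for the preimages of a Siegel disk, although the proof is different.

In §4, we pull the puzzle pieces back along first entries, as in [JI, PE]. We show that a non-degenerate impression must gain an exponential in size at every level. In §5, we prove the theorem.

## 1. Satellite Polynomials, External Rays, and Puzzle Pieces

Fix $t_n=\varepsilon_n/q_n$ with $\varepsilon_n=\pm1$ and $q_n\ge N$. Let $Q_0=1$ and $Q_n=q_1\cdots q_n$. Let $\mathcal H_0$ be the main hyperbolic component, and let $\mathcal H_n$ be the satellite of $\mathcal H_{n-1}$ at internal angle $t_n$. Let $c$ be a limit point of the roots of the $\mathcal H_n$. (By [CS] there is only one. We do not use this.)

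The polynomial $P_c$ is renormalizable with every period $Q_n$. All its cycles are repelling, and its filled Julia set $J$ has no interior. We write it as $f(z)=\lambda z+z^2$, where the ray of angle zero lands at $0$. Let $g_m=f^{Q_m}$. Let $v_1,v_2,\dots$ be the orbit of the critical value, and let $\mathcal P$ be its closure.

The letter $C$ denotes absolute constants, which may change from line to line. "Bounded" means bounded by such a constant. The number $N$ is chosen last.

Let $\psi$ be the Böttcher parametrization of $\mathbf C\setminus J$ by the upper half-plane, so that $\psi(\zeta+1)=\psi(\zeta)$ and $f(\psi(\zeta))=\psi(2\zeta)$. We call $\operatorname{Im}\zeta$ the potential. The impression $X(t)$ of an angle $t$ is the cluster set of $\psi$ at $t$. It is a continuum, and $f(X(t))=X(2t)$. By Carathéodory's theorem, $J$ is locally connected if and only if every $X(t)$ is a point.

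For a binary word $w$, let $[w]$ be the map $\zeta\mapsto(\zeta+w)/2^{|w|}$, where $w$ is read as an integer. Through $\psi$ it is a branch of $f^{-|w|}$. Mark $w$ by the point $[w](\frac12+i)$, and join it by segments to $w0$ and $w1$. This gives a tree. Each infinite branch of the tree stays at bounded hyperbolic distance from the ray with the same digits.

**Definition 1.** The *letters of level $0$* are $0$ and $1$, and $w_0$ is the empty word. Given the two letters of level $m$, let $x$ be the smaller one if $\varepsilon_{m+1}=1$ and the larger one otherwise. Let $y$ be the other letter. Put $q=q_{m+1}$, $r=\lfloor q/2\rfloor$ and $s=q-1-r$. The *letters of level $m+1$* are
$$a=x^ryx^s,\qquad b=x^{r-1}yx^{s+1}.$$
They have length $Q_{m+1}$ and the common prefix $w_{m+1}=x^{r-1}w_m$.

The next theorem is the tuning formula of Douady and Hubbard (see [MI2]), written at a middle position of the cycle instead of at the critical value.

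**Theorem 1.** *The rays of angles $0.aaa\dots$ and $0.bbb\dots$ land at a common point $\alpha_m\notin\mathcal P$, which is fixed by $g_m$. The sector over the open interval $I_m$ between these angles contains $v_n$ exactly for $n$ in one residue class modulo $Q_{m+1}$. Its closure contains the corresponding small Julia set. Moreover, $\overline{I_{m+1}}\subset I_m$.*

Let $Y_m$ be the Jordan domain obtained by cutting this sector at potential $2^{-|w_{m+1}|}$. A component of $f^{-Q_{m+1}}(Y_m)$ which meets $Y_m$ is contained in $Y_m$.

For a letter $e$ of level $m$, let $\gamma_e$ be the path in the tree from $w_m$ to $ew_m$. Let $\gamma_e^k=[e^k]\gamma_e$. These paths are consecutive, and together they follow the ray $0.eee\dots$. By definition,
$$\gamma_a=[x^{r-1}]\gamma_x\cup[x^r]\gamma_y\cup\bigcup_{j=0}^{q-3}[x^ry]\gamma_x^j,\qquad
\gamma_b=[x^{r-1}]\gamma_y\cup\bigcup_{j=0}^{q-2}[x^{r-1}y]\gamma_x^j. \tag{1}$$

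## 2. Near-Parabolic Renormalization and Charts

Let $E$ be the filled ellipse with center $-0.18$ and semi-axes $1.24$ and $1.04$. Let $V$ be the image of $\overline{\mathbf C}\setminus E$ under $z\mapsto-4z/(1+z)^2$. The Inou–Shishikura class consists of the maps $p\circ\varphi^{-1}$, where $p(z)=z(1+z)^2$ and $\varphi$ is univalent on $V$ with $\varphi(0)=0$. These maps have one critical value, $-4/27$, and vanish only at $0$. Let $\mathcal F$ be this class together with the polynomials $\lambda z+z^2$.

The maps $h\in\mathcal F$ with $h'(0)$ near $1$ form a precompact family, and each has a second fixed point $\sigma$ near $0$. Write $h'(0)=e^{2\pi i\omega}$ and $h'(\sigma)=e^{2\pi i\theta}$. The holomorphic index formula gives
$$1/\omega+1/\theta=2\pi i\kappa+o(1)\qquad(\omega\to0), \tag{2}$$
where $\kappa$ is the iterative residue of a nearby parabolic map of the family.

The following theorem collects the standard properties of perturbed Fatou coordinates and the invariance theorem of Inou and Shishikura, in the form for either fixed point and complex rotation numbers. Put $\operatorname{Ex}(u)=-\frac4{27}e^{2\pi iu}$.

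**Theorem 2 [SH, IS, CS].** *There is a constant $C_0$ with the following property. Suppose $h$ is as above, $q$ is large, and $|1/\theta-q|\le1$. Then there is a holomorphic map $\chi$, defined on the strip $\frac12<\operatorname{Re}u<q-C_0$ and on $\{|\operatorname{Im}u|>C_0,\ |\operatorname{Re}u|<4q\}$, such that:*

**(a)** *$h(\chi(u))=\chi(u+1)$, the point $\chi(1)$ is the critical value, and $\chi$ is injective on the strip. It tends to $\sigma$ at the upper end and to $0$ at the lower end. Its image, with $0$ and $\sigma$ added, covers the disk $|z|<1/C_0$. Moreover,*
$$|\chi(u)|\asymp 1/\min\big(q,\,1+\operatorname{dist}(u,q\mathbf Z)\big)\quad\text{for }\operatorname{Im}u\ge-q,$$
*and $|\chi(u)|\le C_0/q$ for $\operatorname{Im}u<-q$.*

**(b)** *For $\pm\operatorname{Im}u>C_0$ we have $\chi(u+q)=\chi(R^\pm(u))$, where $R^\pm$ commutes with $u\mapsto u+1$. At the two ends, $R^+(u)-u\to q-1/\theta$ and $R^-(u)-u\to q+1/\omega$, uniformly in $h$.*

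**(c)** *The map $R=R^+$ extends to a lift, under $\operatorname{Ex}$, of a map $\mathcal Rh$ in the Inou–Shishikura class, which depends continuously on $h$. Its coordinate $\varphi$ extends univalently to a fixed neighborhood of $\overline V$. For $u$ in the correspondingly enlarged domain of $R$, with $|\operatorname{Re}u-q/2|\le q/3$, we have $h^q(\chi(u))=\chi(R(u))$.*

*The intermediate iterates stay in a uniformly compact part of the domain of $h$ and have bounded winding about $0$. All but $C_0$ of them have the form $\chi(u+j)$ or $\chi(R(u)+j-q)$. The others lie outside $\chi(\{|\operatorname{Re}u-q/2|\le q/3\})$.*

The case $|1/\theta+q|\le1$ follows by complex conjugation. The coordinate $u$ is then antiholomorphic, which makes no difference below. In both cases $\mathcal Rh$ has rotation number $\pm q-1/\theta$ at $0$.

**Lemma 1.** *All the maps $f_0=f$, $f_{m+1}=\mathcal Rf_m$ are defined, and $|1/\theta_m-\varepsilon_{m+1}q_{m+1}|\le2/N$.*

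**Proof.** Move the parameter along the boundaries of $\mathcal H_0,\mathcal H_1,\dots$, from each root to the next. We claim that on the $n$-th arc the maps $f_0,\dots,f_n$ are defined, that $|1/\theta_m-\varepsilon_{m+1}q_{m+1}|\le1$ for $m<n$, and that $\sigma_n$ represents the indifferent cycle.

Where the claim holds, $|\theta_n|\le1/N$. By (2) and $\omega_{m+1}=\varepsilon_{m+1}q_{m+1}-1/\theta_m$, descending induction gives $|\omega_m|\le2/N$ for all $m\le n$. Thus the inequalities hold with room to spare, and the claim is both open and closed along the arc.

At the end of the arc, $f_{n+1}$ is defined and is parabolic. On the next arc, its fixed point $\sigma_{n+1}$ represents the cycle which bifurcates from the parabolic one. This proves the claim. The lemma follows by passing to the limit $c$ at each fixed level. ∎

We attach the index $m$ to the objects belonging to $f_m$, and write $q=q_{m+1}$ and $q'=q_{m+2}$. We call $\operatorname{Im}u$ the *height* of $\chi(u)$. Near $\sigma$ it is defined all around $\sigma$, up to an error less than $1$.

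**Lemma 2.** *If $H$ is a large constant, then $\operatorname{Im}R^-(u)\ge\operatorname{Im}u+1$ for $\operatorname{Im}u\le-H$. Consequently, the backward orbit of such a point under the branch fixing $0$ stays below height $-H$. For a given $\eta>0$ and $N$ large, the number of its points with $|z|>\eta$ is bounded in terms of $\eta$.*

**Proof.** By (2) and Lemma 1, it is enough to show that $\operatorname{Re}\kappa\ge1/5$. For $z+z^2$ we have $\kappa=1$.

In the coordinate $-4/z$, a parabolic map of the Inou–Shishikura class is $F\circ\varphi^{-1}$, where
$$F(z)=z(1+1/z)^6(1-1/z)^{-4}=z+10+49/z+\cdots$$
and $\varphi(z)=z+c_0+c_1/z+\cdots$ is univalent and zero-free on $|z|>1.42$. Hence $|c_0|\le2.84$ and $|c_1|\le1.42^2$. Therefore $\kappa=(49-c_1)/(10-c_0)^2$ has real part at least $1/5$. The last assertion follows from Theorem 2(a). ∎

Fix large constants $H\ll H_1$. Let $A_m^+$ be the open disk about $\sigma_m$ formed by the points of height greater than $H$. Let $A_m$ be the closed disk of height at least $H_1$. In the hyperbolic metric of $A_m^+$,
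$$\operatorname{diam}A_m\le C\log q_{m+1}. \tag{3}$$
A subset of $A_m$ of $u$-diameter $D$ has hyperbolic diameter at most $C\log(2+D)$.

Let $W_m$ be the union of $A_m^+$ and the image of the part of the strip above height $-q$. It is simply connected, avoids $0$, and has bounded winding about $0$. We embed it in the plane of $f$ by
$$\pi_0=\mathrm{id},\qquad \pi_{m+1}=\pi_m\circ\chi_m\circ\operatorname{Ex}^{-1}.$$
Here we use a branch of $\operatorname{Ex}^{-1}$ on $W_{m+1}$ with values in $|\operatorname{Re}u-q/2|\le q/8$. The results of this section hold for every such branch. One will be chosen in §3.

We identify $W_m$ with its image and call $u$ the *chart of level $m$*. Points with $|\operatorname{Re}u-q/2|\le q/4$ are called *central*. In this chart $g_m$ acts as $u\mapsto u+1$, and $g_{m+1}$ acts as $R_m$ on the central part of the domain of $R_m$. These identities hold near $\sigma_m$, and hence everywhere by analytic continuation.

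All the charts lie in a fixed bounded set. Thus
$$\text{a point which lies in a chart after } n \text{ iterates of } f \text{ has potential at most } C2^{-n}. \tag{4}$$

Call an orbit of $f_m$ *regular* if it consists of steps inside $W_m$ and of passages as in Theorem 2(c) from central points.

**Lemma 3.** *The $f$-orbit corresponding to a regular orbit of $f_m$ meets $W_m$ only at points of that regular orbit. The critical orbit of $f_m$ is regular. The central points of $\{v_n\}$ in the chart of level $m$ are the points*
$$R_m^i(j)=v_{n_m+(j-1)Q_m+iQ_{m+1}},\qquad i\ge0,\quad j\in\mathbf Z,$$
*where $1\le n_m\le Q_m$.*

**Proof.** A regular orbit of $f_{m+1}$ has bounded winding. It therefore lifts to a central orbit of $R_m$, and so to a regular orbit of $f_m$. By Theorem 2(c), the central points of the latter are integer translates of the points of the $R_m$-orbit. Only the untranslated points can lie in the chosen lift of $W_{m+1}$. The first assertion follows by induction on $m$.

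The initial segment $\chi(1),\chi(2),\dots$ of the critical orbit is regular at every level. Lifting such segments from arbitrarily deep levels gives the other assertions. ∎

**Lemma 4.** *For $i\le Q_{m+1}$, every branch of $f^{-i}$ is univalent on $A_m^+$. Call the branch which keeps $\sigma_m$ periodic the main branch. The images of all other branches omit $\mathcal P$. The points $v_n$ in the image of the main branch belong to one residue class modulo $Q_m$.*

**Proof.** By Lemma 3, a point $v_n\in A_m^+$ lies on the critical orbit of $f_m$. The first three passages of that orbit are below height $H$. Since $f_{m+1}$ vanishes only at $0$, a high passage is preceded by a high passage. So the $q$ preceding points of this orbit are the preimages under the branch of $f_m^{-1}$ fixing $\sigma_m$. This gives all three statements. ∎

Consider the curve $\chi_{m+1}([1,q'/2])$, continued to $0$ along $\chi_{m+1}(q'/2-it)$, $t\ge0$. Its lifts under $\operatorname{Ex}$ are disjoint arcs from the integers to the upper end of the chart of level $m$. We call them the *slits*. The map $R_m$ sends each slit into itself, apart from a portion at heights at least $\frac1{2\pi}\log q'-C$.

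**Lemma 5.** *There are a constant $\delta>0$ and a closed connected set $O$, invariant under $u\mapsto u+1$ and bounded below, which contains the slits, the half-plane $\operatorname{Im}u\ge H$, and the central part of $\mathcal P$. It has the following properties.*

**(a)** *On its $\delta$-neighborhood $O_\delta$, three iterates of $R_m$ are defined, and $\operatorname{Im}R_m(u)\ge H_1-1$ implies $\operatorname{Im}u\ge H+2$.*

**(b)** *Let $Z$ be a central continuum which avoids $O_\delta$ and lies within distance $L$ of an integer, where $2\le L\ll N$. Then $Z$ has hyperbolic diameter at most $C\log L$ in a simply connected domain $\Omega(Z)$ of the chart which avoids $O$.*

**Proof.** Lift the hyperbolic radii of the domain of $f_{m+2}$ to the chart of level $m+1$, starting from central points. Take the images of these arcs under the first $q'$ iterates of $f_{m+1}$. They end at $\sigma_{m+1}$ and have bounded winding about $0$. Together with $\chi_{m+1}([1,q'/2])$, they cover the critical orbit of $f_{m+1}$.

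Let $O$ be the closure of the union of their lifts under $\operatorname{Ex}$, the slits, and the half-plane. The same passages are defined on the enlarged domain of Theorem 2(c), and they can be continued for many more steps in the strip. By compactness, this gives $\delta$ and the three iterates. The second statement of (a) holds for large $H_1$, because $f_{m+1}$ vanishes only at $0$.

For (b), let $\Omega(Z)$ be the component containing $Z$ of the concentric disk of radius $2L+C$ with $O$ removed. It is simply connected. A lowest point of $O$ is joined to the upper half-plane by a continuum in $O$ of bounded width. Hence any subcontinuum of $Z$ of width greater than some constant passes below $O$, at distance at least $\delta$.

So either $Z$ is covered by boundedly many $\delta/2$-disks, or each of its points is joined to the half-plane below $O$ by a bounded chain of such disks. In that half-plane the remaining distance is at most $C\log L$. ∎

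We shall often use the following consequence of Koebe's theorems. If a simply connected domain omits a point at chart distance at most $d$ from $u$, and the chart is univalent on a disk of radius $2d$ about $u$, then the hyperbolic metric of the domain at $u$ is at least $|du|/(Cd)$.

**Lemma 6.** *Let $\mathcal P'$ be the closure of $\{v_n\}$ after at most two residue classes modulo $Q_{m+1}$ are deleted. Let $y_*=\frac1{2\pi}\log q'$. Consider the points of $A_m$ and the central points of height at least $-2$. Up to height $y_*+q/10$, the hyperbolic metric of $\mathbf C\setminus\mathcal P'$ at these points is at least*
$$\frac{|du|}{C\,\big(1+\max(0,\operatorname{Im}u-y_*)\big)} .$$

**Proof.** The point $\chi_{m+1}(k)$, for $1\le k\le q'/2$, lifts to a horizontal row of postcritical points. The row has spacing $1$ and height $\frac1{2\pi}\log k+O(1)$, and its points belong to different classes. Choose two undeleted points of the nearest row whose distances from each other and from $u$ are comparable to the denominator. Now compare with the twice punctured plane, using Koebe's theorem. ∎

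## 3. Bounds for Periodic External Rays

By Lemma 3, the central critical values of $g_{m+1}$ are the integers. Continue the main branch of $g_{m+1}^{-1}$ from $A_m$ down the slit ending at $j$, once around $j$, and back. The result is a branch $M_j$ on $A_m^+$, which we call a *mirror branch*.

The direction around $j$ does not matter, since the local degrees over $j$ are at most two. The slit may be replaced by a vertical arc, since any two arcs in $\mathbf C$ from $-4/27$ to $0$ are isotopic.

**Definition 2.** Level $m$ is *$L$-bounded* if the following hold in its chart.

**(i)** For the letters $a,b$ of level $m+1$, the set $\gamma_a\cup\gamma_b$ lies within distance $L$ of $\lfloor q/2\rfloor$. The branch $[x]$ moves the initial point of these paths by $-1$.

**(ii)** For $|j-q/2|\le q/8$, the branch $M_j$ is not the main branch, and $M_j(A_m)$ lies within distance $L$ of $j$.

Suppose level $m$ is $L$-bounded, where $L$ is large and $N$ is large in terms of $L$. Put $\ell=\log L$.

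The paths $\gamma_a,\gamma_b$ have potential at least $2^{-2Q_{m+1}}$. By (4) and Lemma 5(a), they avoid $O_\delta$. The set $M_j(A_m)$ also avoids $O_\delta$, because a point of $O_\delta$ which is mapped into $A_m$ lies in the image of the main branch. Thus Lemma 5(b) applies to $\gamma_a\cup\gamma_b$ and to $M_j(A_m)$.

**Lemma 7.** *Let $Z$ be one of these sets, and let $h$ be a branch of $g_{m+1}^{-n}$ on $\Omega(Z)$ with $n\le2q'$. Suppose $h(Z)$ contains a point of the chart of level $m+1$ at distance at least $C\ell$ from both sides of the strip. Then $h(Z)$ has bounded height and diameter at most $C\ell$ in that chart.*

**Proof.** Choose a large constant $H_2$. By Theorem 2(a) and (b), a point at level $m+1$ with $|\operatorname{Im}u|\ge H_2$ stays near $0$ for $2q'$ iterates of $f_{m+1}$. In the chart of level $m$, its orbit therefore stays in $O$.

So the simply connected domain $h(\Omega(Z))$ omits all such points. Its hyperbolic metric in the band $|\operatorname{Im}u|<H_2$ is at least $|du|/C$. Since $Z$ has hyperbolic diameter at most $C\ell$, the lemma follows. ∎

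Thus passing to the next chart replaces a length $L$ by its logarithm. To use this, we must show that the periodic rays enter the next chart quickly.

**Lemma 8.** *Let $e$ be a letter of level $m+1$, and let $z_k$ be the initial point of $\gamma_e^k$. There are $k_0\le C\ell$ and $u_0$ with*
$$|\operatorname{Im}u_0|\le C_0,\qquad q'-k_0-C\le\operatorname{Re}u_0<q'-C_0,$$
*such that, for $k_0\le k\le\ell^2$, the point $z_k$ is the point $u_0-(k-k_0)$ of a chart of level $m+1$. Near these points the other letter acts as a mirror branch.*

**Proof.** Let $S$ be the $u$-plane of level $m$ with the slits removed. Let $B$ be the hyperbolic ball of radius $\ell^4$ about $z_0$ in $S$. For large $N$, a slightly larger ball is central and lies far below height $y_*$. The branches $[a]$ and $[b]$ extend from $z_0$ to univalent maps $h_a,h_b$ on that larger ball.

Their images omit the slits, by forward invariance. By Koebe's theorem, $h_a(B)$ and $h_b(B)$ are central, and so lie in $S$. By the Schwarz lemma, both maps are $(1+e^{-\ell})$-Lipschitz on the ball of half the radius. Since $\gamma_e$ has diameter at most $C\ell$ in $S$, the first $\ell^2+1$ paths $\gamma_e^k$ stay in that half ball, and $\gamma_e^{k+1}=h_e(\gamma_e^k)$.

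The identity $xb=ax$ and Definition 2(i) give
$$h_b(u)=h_a(u-1)+1. \tag{5}$$
The two branches are different, so their images are disjoint.

*No $z_k$ with $k\ge1$ has height at most $-H$.* Otherwise $h_e$ would be inverse to $R_m^-$ near $z_{k-1}$. By continuation it would commute there with the unit translation, and (5) would give $h_a=h_b$.

*The $z_k$ stay a definite distance from the slits, as long as their heights are bounded.* Indeed, points near a slit remain in the chart for $q'/3$ iterates of $g_{m+1}$. But $z_k$ has potential at least $2^{-(k+1)Q_{m+1}}$, so (4) applies.

*Some $z_{k_0}$ with $1\le k_0\le C\ell$ has height at least $H$.* Suppose $z_k$ has height less than $H$. By (5), the image of $h_e$ omits one of the points $z_k\pm1$, which are at bounded distance from $z_k$ in $S$. So $h_e$ contracts by a definite factor on the unit ball about $z_{k-1}$. Hence the distances $d_k=d_S(z_k,z_{k+1})$ satisfy
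$$d_k\le(1+e^{-\ell})d_{k-1}-C^{-1}\min(1,d_{k-1}).$$
If this persisted for $C\ell$ steps, $h_e$ would have an attracting fixed point in the central part of the chart, and the ray $0.eee\dots$ would land there. This is impossible, since $\alpha_m$ is fixed by $g_m$, which acts as a translation.

By Theorem 2(a), $\operatorname{Ex}(z_{k_0})=\chi_{m+1}(u_0)$ for some $u_0$ far from $q'\mathbf Z$. By (4), the orbit of this point leaves the charts within $k_0+2$ iterates of $g_{m+1}$. This forces the stated bounds on $u_0$.

Near $z_{k_0-1}$ the map $h_e$ is the main branch. It remains so along the horizontal line through $u_0$, which is disjoint from the slits in this range. This gives the positions of the $z_k$.

Finally, by (5), the branch of the other letter is the main branch near $z_k+1$ or near $z_k-1$. The slits are nearly vertical at these heights, so a path in $S$ from that point to $z_k$ goes around the tip of exactly one slit. Thus near $z_k$ this branch is some $M_j$. ∎

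**Theorem 3.** *There are constants $L_*$ and $K$ such that, for $N$ large, the charts can be chosen so that every level is $L_*$-bounded. Moreover, let $e$ be a letter of level $m+1$. In a chart of level $m+1$, the paths $\gamma_e^k$ with $K\le k\le q'-2K$ are integer translates of one another, and $\gamma_e^k$ lies at bounded distance from $q'-k$.*

**Proof.** We show that if level $m$ is $L$-bounded, then level $m+1$ is $C\ell^2$-bounded. Here $x,y$ denote the letters of level $m+1$.

Take $K=C_1\ell$ with a large constant $C_1$. By Lemmas 7 and 8, $\gamma_e^K$ lies in a chart of level $m+1$, within distance $C\ell$ of $q'-K$, where $C$ does not depend on $C_1$. The next path is the lift of $\gamma_e^K$ starting at $z_K-1$, so it is the translate $\gamma_e^K-1$. Continuing in this way gives the statement about translates. Choose $\pi_{m+1}$ so that it holds for $e=x$.

For $K\le k\le q'-2K$, the paths $\gamma_x^k$ lie in $A_m$, by Theorem 2(a). By Lemma 8, $[y]$ acts on all of them as a single mirror branch $M_j$.

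*Proof of (i).* Use (1) at the new level. The terms involving $\gamma_x^k$ with $K\le k\le q'-2K$ form a connected subset of the image of $M_j(A_m)$ under one branch. There are at most $3K+2$ other terms, and each is the image of $\gamma_x$ or $\gamma_y$ under a branch of $g_{m+1}^{-n}$ with $n\le2q'$.

These sets form a chain which starts within distance $C\ell$ of $q'/2$. Apply Lemma 7 to them in turn. The whole chain lies within distance $CK\ell\le C\ell^2$ of $q'/2$.

*Proof of (ii).* Let $M'_j$ be a mirror branch at level $m+1$, defined by a vertical arc. It is a branch of $g_{m+1}^{-q'}$. Its first $j-1$ steps are main. They rotate $A_{m+1}$ and carry the vertical arc to the one ending at $\chi_{m+1}(1)$.

After this rotation, divide $A_{m+1}$ into two parts. The *near* part is at bounded $u$-distance from $q'\mathbf Z$, and has bounded hyperbolic diameter in $A_{m+1}^+$. The *far* part is the rest. With a suitable constant, the far part is connected and lies in $A_m$.

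Within the strip, the vertical arc can be deformed to the real segment which defines a slit of level $m$. So on the far part the next step is a mirror branch of level $m$. In particular, $M'_j$ is not the main branch. Also, the image of the far part under $M'_j$ lies in the image of some $M_i(A_m)$ under a branch of $g_{m+1}^{-(q'-j)}$.

Take a point of bounded height above $j$ in the far part. It is reached from the main branch along a path of bounded length in the slit plane. The continued branch omits the integers, so by Koebe's theorem the image of this point is at bounded distance from $j$. Lemma 7 now bounds the image of the far part by $C\ell$.

The domain $M'_j(A_{m+1}^+)$ omits $\mathcal P$, by Lemma 4. So Koebe's theorem bounds the image of the near part as well.

*The initial level.* The polynomial $f$ is close to $z+z^2$. Let a small fixed disk about $0$ play the role of $A_{-1}$, and let its mirror branch be the branch of $f^{-1}$ with values near $-\lambda$. The image of this branch, and the paths $\gamma_0,\gamma_1$, have fixed simply connected neighborhoods which avoid $\mathcal P$ and a disk about $0$.

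For $z+z^2$ the ray of angle zero enters the repelling petal, and this persists under perturbation. Thus the conclusions of Lemmas 7 and 8 hold with $\ell$ bounded. The argument above then shows that level $0$ is $L_0$-bounded for a constant $L_0$.

Choose $L_*\ge L_0$ so large that $C(\log L_*)^2\le L_*$, and then choose $N$. The theorem follows by induction. ∎

## 4. Pull-Backs of Puzzle Pieces

Let $U_m$ be the disk of points of potential less than $C2^{-Q_m}$, where $C$ is so large that $U_m$ contains $W_m$ and $\overline{Y_m}$. Then $f^{-1}(U_m)\subset U_m$ and $\bigcap_m U_m=J$.

The *size* of a path in $U_m\setminus\mathcal P$ is the hyperbolic diameter of a lift to the universal cover. Pulling back by $f$ does not increase size. A *cell* is a disk mapped into $U_m\setminus\mathcal P$ with a lift of bounded diameter.

**Lemma 9.** *We have $\alpha_m=\sigma_m$. The boundary of $Y_m$ consists of an arc $\Gamma_1$ of bounded size and a complementary arc through $\alpha_m$. The endpoints of $\Gamma_1$ are joined in $A_m$ by an arc of bounded length in the metric of $A_m^+$.*

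*The complementary arc is obtained from a path $\Gamma_2\subset A_m$ through $\alpha_m$ by pushing across finitely many cells. Each cell meets $\Gamma_2$, and all but boundedly many cells lie in $A_m$.*

**Proof.** Cut each of the two rays into arcs corresponding to the paths $\gamma_e^k$. By Theorem 3 and Lemma 5(b), these arcs have bounded size. By Lemma 6, a set of bounded size lies in $A_m$ if it contains a point whose height exceeds a large constant.

Put $k_1=\lfloor q'/2\rfloor$. By Theorem 3, there is a constant $K_1$ such that the arcs with $K_1\le k\le k_1$ lie in $A_m$. Let $\Gamma_1$ consist of the equipotential arc and the first $K_1$ arcs of both rays. Its endpoints lie in a bounded part of $A_m$, as required.

The paths $\gamma_e^k$ with $k$ near $k_1$ are central at level $m+1$. By (4), they avoid the set $O_\delta$ of that level. Since they are translates of one another, their union passes below $O$. So Lemma 5(b) gives a path $\tau$ of bounded size from $z_{k_1}$ to a point $u$ of fixed large negative height at level $m+1$. The four paths
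$$\gamma_e^{k_1},\qquad\tau,\qquad\tau-1,\qquad[u-1,u]$$
bound a cell. Enlarge it by the strip between $\gamma_e^{k_1}$ and the corresponding arc of the ray.

Pull this cell back repeatedly by $g_{m+1}$ along the ray. We get a chain of cells between the ray and the successive preimages of $[u-1,u]$ under the main branch. Call the union of these preimages the reference path.

The main backward $g_m$-orbit of a point of $[u-1,u]$ circles around $\sigma_m$. Its successive central passages project under $\operatorname{Ex}$ to the backward orbit of $f_{m+1}$ described in Lemma 2. Hence the reference path stays in $A_m$, and all but boundedly many of its segments are above any prescribed constant height.

Thus all but boundedly many cells lie in $A_m$, and so does the tail of the ray. Its landing point is $\sigma_m$, the only fixed point of $g_m$ in $A_m$. On each side, let $\Gamma_2$ follow the ray up to index $k_1$, then follow the reference path past the last exceptional cell, and then return to the ray. ∎

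**Definition 3.** For an angle $t$, let $b_m(t)$ be the supremum of the diameters, in the hyperbolic metric of $A_m^+$, of all continua contained in $X(2^kt)\cap A_m$ for some $k\ge0$. It is zero if there are none.

By (3),
$$b_m(t)\le C\log q_{m+1}. \tag{6}$$

**Lemma 10.** *Suppose the orbit of $t$ enters $I_m$. Then there are integers $n\ge0$ and $i\le Q_{m+1}$, a holomorphic map $\phi:\mathbf D\to U_m$, and a continuum $\tilde X\subset\mathbf D$ mapped homeomorphically onto $X(t)$, such that:*

**(a)** *The maps $\phi,f\circ\phi,\dots,f^n\circ\phi$ omit a set $\mathcal P'$ obtained from $\mathcal P$ by deleting at most two residue classes modulo $Q_m$.*

**(b)** *Any two points of $\tilde X$ are joined by a path of hyperbolic length at most $C(1+b_m(t))$. Each point of this path is at bounded distance from a point which $f^{n+i}\circ\phi$ maps into $A_m^+$.*

**Proof.** Let $k$ be the first time at which $2^kt\in I_m$. For $j\le k$, let $Y^j$ be the component of $f^{-j}(Y_m)$ containing the tail of the ray of angle $2^{k-j}t$. Its *vertices* are the preimages of $\alpha_m$ on its boundary.

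Call $Y^j$ *attached* if it meets $\mathcal P$ or has a periodic vertex. This property passes to forward images. If $Y^{Q_{m+1}}$ were defined and attached, it would lie in $Y_m$, contrary to the choice of $k$.

Let $i$ be the least index for which $Y^i$ is not attached, or let $i=k$ if there is none. Then $i\le Q_{m+1}$. Put $n=k-i$. By Theorem 1, the map $f^i:Y^i\to Y_m$ has degree at most two.

Pull back $A_m^+$ by the branches of $f^{-i}$ at the vertices of $Y^i$. If $Y^i$ is not attached, these branches are not main, and we put $\mathcal P'=\mathcal P$. Otherwise $n=0$, and we delete the classes present in $Y^i$ and in the image of the main branch. By Lemma 4, in both cases $\overline{Y^i}$ and these pull-backs lie in $U_m\setminus\mathcal P'$.

Lift $\overline{Y^i}$ to the universal cover $\mathbf D$ of $U_m\setminus\mathcal P'$. Lift with it the cells of Lemma 9 and the one or two pull-backs of $A_m$, which we call $\tilde A_1,\tilde A_2$. Let $\tilde X$ be the lift of $X(2^nt)\subset\overline{Y^i}$.

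Push the lifted boundary across the cells. Then replace each lift of $\Gamma_2$ by the lift of the short arc with the same endpoints. The result is a closed curve of bounded diameter. Its winding number about a point changes during these moves only if the point lies in a cell or in some $\tilde A_j$. Therefore
$$\tilde X\subset\tilde A_1\cup\tilde A_2\cup B_1\cup\dots\cup B_d,$$
where $d$ is bounded and the $B_l$ are balls of bounded radius, each meeting some $\tilde A_j$.

Remove the interiors of the balls from $\tilde X$. Each remaining component lies in one $\tilde A_j$, and has diameter at most $b_m(t)$ in the corresponding lift of $A_m^+$. It is either all of $\tilde X$ or it meets one of the balls. Since $\tilde X$ is connected, this gives the paths in (b).

If $n=0$, let $\phi$ be the covering map. If $n>0$, then $\mathcal P'=\mathcal P$. In this case let $\phi$ be the lift of the covering map under $f^n$ along the orbit of $X(t)$. ∎

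**Lemma 11.** *If the orbit of $t$ enters $I_{m+1}$ infinitely often, then*
$$b_m(t)\le C\log\big(2+b_{m+1}(t)\big).$$

**Proof.** Put $\Lambda=1+b_{m+1}(t)$. Suppose some $X(2^kt)\cap A_m$ contains a continuum $Z$ of $u$-diameter $D\le q/100$. We shall show that $D\le C\Lambda$. Then either $q\le C\Lambda$, and (6) applies, or every continuum in Definition 3 has $u$-diameter at most $C\Lambda$. In both cases the lemma follows.

After applying an iterate of $g_m$, we may assume that $Z$ lies over the middle of the strip. Apply Lemma 10 at level $m+1$ to the impression containing $Z$. Let $\eta$ be one of the paths in Lemma 10(b).

*Claim: at points of $\eta$ whose images are central and have height at least $-2$, the map $\phi$ is $C$-Lipschitz from the hyperbolic metric to $|du|$. Also, $\phi(\eta)$ avoids $\sigma_m$.*

Fix a large constant $C_2$. Up to height $y_*+C_2$, the Lipschitz bound follows from Lemma 6 and the Schwarz lemma.

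Consider a point $w\in\phi(\eta)$ above that height. Follow its orbit through its successive passages over the middle of the strip. These occur at intervals of at most $2Q_{m+1}$, and they project to an orbit of $f_{m+1}$.

Suppose the orbit is still above height $y_*+C_2$ at its last passage up to time $n$. By Lemma 10(a) and Lemma 6, all points at bounded distance from it are then far above $y_*$, provided $C_2$ is large. By Theorem 2(a), they project to points below height $-q'$ at level $m+1$. Their orbits stay at negative heights for $2q'$ iterates of $f_{m+1}$.

By Lemma 3, none of these points can reach $A_{m+1}^+$ by time $n+i$. This contradicts Lemma 10(b). The same argument excludes $w=\sigma_m$.

So at some first passage, at a time at most $n$, the orbit of $w$ comes down to height $y_*+C_2$. There Lemma 6 applies to the corresponding iterate of $\phi$. By Lemma 2, all iterates of the inverse branch of $f_{m+1}$ fixing $0$ are univalent on a disk $|z|<1/(Cq')$. By Koebe's theorem they distort $|dz/z|$ by a bounded factor on the smaller disk in question. Since $|dz/z|=2\pi|du|$, the claim follows.

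Thus the part of $\phi(\eta)$ which is central and above height $-2$ has $u$-length at most $C\Lambda$. If $Z$ has vertical extent at least $D/2$, join its highest and lowest points by $\eta$. We get $D\le C\Lambda$.

Otherwise $Z$ has horizontal extent at least $D/2$. Join its leftmost and rightmost points by $\eta$. The curve $\phi(\eta)$ meets at most $C\Lambda$ of the vertical half-lines which rise from central integers.

Suppose $D$ is much larger than $\Lambda$. Then we can choose two such half-lines missed by $\phi(\eta)$, rising from points $j,j'\in\mathcal P'$, with $j$ between the two chosen points and $j'$ to the right of $Z$. Together with $\sigma_m$ they form an arc from $j$ to $j'$.

Close up $\eta$ by a path near the lift of $Z$. The image of this loop crosses the arc with algebraic intersection number $\pm1$. But it is contractible in $\mathbf C\setminus\mathcal P'$, so it has winding number zero about both $j$ and $j'$. This is a contradiction. ∎

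## 5. The Local Connectivity of Satellite Julia Sets

**Theorem 4.** *There is an absolute constant $N$ with the following property. Let $P_c$ be the infinitely satellite renormalizable polynomial with rotation numbers $\varepsilon_n/q_n$, where $\varepsilon_n=\pm1$ and $q_n\ge N$. Then the following are equivalent:*

**(1)** *$J_c$ is locally connected;*

**(2)** *the small Julia sets containing the critical point shrink to that point;*

**(3)** *$\liminf_{n\to\infty}(\log^*q_n-n)=-\infty$.*

**Proof.** *(3) implies (1).* Suppose some impression $X(t)$ is not a point.

We first show that the orbit of $t$ enters every $I_m$ infinitely often. Let $t'$ be a limit point of the orbit. If $X(t')$ missed $\mathcal P$, then, being a full continuum, it would have a bounded simply connected neighborhood missing $\mathcal P$. Infinitely many $X(2^kt)$ would lie in a fixed compact subset of this neighborhood. The corresponding inverse branches of $f^k$ form a normal family, and their limits take values in $J$ and so are constant. This would make $X(t)$ a point.

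Hence $X(t')$ meets $\mathcal P$. By Theorem 1, some iterate of $X(t')$ meets $Y_{m+1}$. The corresponding iterate of $t'$ lies in $\overline{I_{m+1}}\subset I_m$, which proves the assertion.

Next, $b_m(t)\to\infty$. Otherwise, along a subsequence, Lemma 10 gives holomorphic maps $\mathbf D\to U_m$ which send a fixed ball onto sets containing $X(t)$. A limit of these maps is non-constant and takes values in $J$. But $J$ has no interior.

By Lemma 11, for all large $m$,
$$\frac{b_{m+1}(t)}{2C}\ge\exp\Big(\frac{b_m(t)}{2C}\Big).$$
So there is a $k$ such that $b_m(t)\ge e_{m-k}$ for all large $m$. By (6), $\log^*q_n-n$ is bounded below. Thus (3) fails.

*(1) implies (2).* The small Julia set of period $Q_{m+1}$ containing the critical point lies in the closure of a pull-back of $Y_m$ of degree at most two. The boundary of this pull-back consists of at most two images under $\psi$ of curves of diameter at most $C2^{-|w_{m+1}|}$. If $J$ is locally connected, $\psi$ is uniformly continuous near the real line. So the diameters tend to zero.

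*(2) implies (3).* Suppose $q_{m+1}\ge e_{m-k}$ for some $k$ and all large $m$. Fix a large $n$. For $m\le n$ put
$$i_m=\lfloor q_{n+1}/2\rfloor\,Q_n/Q_m,\qquad p_m=f_m^{i_m}(\chi_m(1)).$$
By Theorem 2(a), $|p_n|\le C/q_{n+1}$.

If $p_{m+1}$ is near $0$, the corresponding passage of the critical orbit of $f_m$ has height $\frac1{2\pi}\log(1/|p_{m+1}|)+O(1)$. As in Lemma 4, the point $p_m$ has the same height up to a bounded error. Hence
$$\frac1{|p_m|}\ge\frac1C\min\Big(q_{m+1},\ \log\frac1{|p_{m+1}|}\Big).$$
Descending induction gives $1/|p_m|\ge\sqrt{e_{m-k}}$ for $m_0\le m\le n$, where $m_0$ is large and independent of $n$.

Thus $p_{m_0}$ stays outside a fixed neighborhood of the critical value of $f_{m_0}$. In the plane of $f$, these two points lie on the critical orbit, and their indices differ by a multiple of $Q_n$. So the small Julia sets of period $Q_n$ containing the fixed point $v_{n_{m_0}}$ of the critical orbit do not shrink. They are the images under $f^{n_{m_0}}$ of those containing the critical point. Thus (2) fails. ∎

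Theorem 4 and [BLOT] give the following corollary.

**Corollary 1.** *Suppose $q_n\ge N$, $q_n\to\infty$, and condition (3) holds. Then $J_c$ is locally connected, although $P_c$ has no a priori complex bounds along any sequence of renormalizations. This applies to $q_n=N+n$, and to $q_n=N+\lceil e_{\lfloor n/2\rfloor}\rceil$.*

**Corollary 2.** *The Julia set can fail to be locally connected while $q_{n+1}=q_n$ for a set of $n$ of density one. In particular, the convergence of $\sum q_{n+1}^{-1/q_n}$ is not necessary for this failure.*

**Proof.** Take $q_n=N+\lceil e_{2^{j+1}}\rceil$ for $2^j\le n<2^{j+1}$. Then $\log^*q_n\ge n$, so (3) fails. ∎

**Remark 1.** The theorem does not cover sequences with denominators smaller than $N$, or rotation numbers $p_n/q_n$ with other numerators. The first restriction comes from Theorem 2. For general numerators the criterion should also involve the continued fraction of each $p_n/q_n$.
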